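\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{tm}{Theorem}[section]
\newtheorem{lemma}[tm]{Lemma}
\newtheorem{prop}[tm]{Proposition}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\PW}{\mathrm{PW}^\infty}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\norm}[1]{\lVert#1\rVert}

\begin{document}
\begin{abstract}
We study the recovery of a Schwartz function from samples, with derivatives,
of the function and of its Fourier transform. We prove uniqueness under a
sharp condition on the weighted Beurling densities of the two sampling sets.
As a consequence, radial functions admit an interpolation formula with $k-1$
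derivatives at the radii $\sqrt{\alpha kn}$ whenever $\alpha<1$. At the
critical value $\alpha=1$ we show that no such formula exists for $k=3$ in odd
dimensions. This gives a negative answer to a question of Cohn, Kumar, Miller,
Radchenko, and Viazovska.
\end{abstract}

\title[Fourier interpolation with derivatives]
{Fourier interpolation with derivatives above and at the critical density}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction and results}
A Fourier interpolation formula reconstructs a function $f$ from discrete
samples of $f$ and of $\hat f(\xi)=\int f(x)e^{-2\pi ix\cdot\xi}dx$. Radchenko
and Viazovska~\cite{RV} found such a formula for even Schwartz functions on
the line, with the nodes $\sqrt n$; see~\cite{St} for higher dimensions.
Cohn, Kumar, Miller, Radchenko, and Viazovska~\cite{CKMRV} reconstructed radial
functions in dimensions $8$ and $24$ from values and first derivatives at the
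radii $\sqrt{2n}$, and used this to prove the universal optimality of the $E_8$
and Leech lattices. The second formula takes twice as many measurements at
half as many nodes, and it is natural to ask whether this pattern continues.

To describe the problem, fix $d,k\in\bN$ and $\alpha>0$, and put
$r_n=\sqrt{\alpha kn}$. For a radial function on $\bR^d$ we write $f^{(j)}(r)$
for its radial derivatives. We look for a formula
\begin{equation}\label{eq:formula}
f=\sum_{j=0}^{k-1}\sum_{n\ge0}f^{(j)}(r_n)\,a_{n,j}
+\sum_{j=0}^{k-1}\sum_{n\ge0}\hat f^{(j)}(r_n)\,b_{n,j}
\end{equation}
that holds for all radial $f$ in the Schwartz space $\cS(\bR^d)$. The value
$\alpha=1$ is critical in view of Kulikov's necessary density
condition~\cite{Ku}. Open Problem~7.1 of~\cite{CKMRV} asks whether, for
$\alpha=1$ and arbitrary $d$ and $k$, the samples determine $f$ and yield an
interpolation formula. The known formulas for $k\le2$ rest on modular forms,
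and for $k\ge3$ the group that underlies them is no longer discrete.

We measure convergence in the Hilbert spaces $\cH_N$ with norm
\[
\norm f_{(N)}^2=\int_{\bR^d}(1+|x|^2)^N\big(|f(x)|^2+|\hat f(x)|^2\big)\,dx .
\]
These norms define the topology of $\cS$. Our main result is the following.

\begin{tm}\label{th:main}
(i) Let $\alpha<1$ and $d,k,N\in\bN$. Then there are $a_{n,j},b_{n,j}\in\cH_N$,
with norms of at most polynomial growth in $n$, such that \eqref{eq:formula}
holds for all radial $f\in\cS(\bR^d)$, with absolute convergence in $\cH_N$.

(ii) Let $\alpha=1$ and $k=3$, and let $d$ be odd. Then there is no formula
\eqref{eq:formula}. This remains true if $a_{n,j},b_{n,j}$ are allowed to be
tempered distributions, the six series are only required to converge in
$\cS'$, and an operator of finite rank may be added to the right-hand side.
\end{tm}

Thus the question about interpolation formulas has a negative answer, already
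for even functions on the line, although an arbitrarily small contraction of the
nodes produces a formula. We do not decide whether the samples still
\emph{determine} $f$ when $\alpha=1$ and $k\ge3$. Neither do we treat other
pairs $(d,k)$ at $\alpha=1$, or series that converge only pointwise.

Part (i) comes from a density theorem for arbitrary nodes. A \emph{set with
multiplicity} $(\Lambda,m_\Lambda)$ consists of a locally finite set
$\Lambda\subseteq\bR$ and a function $m_\Lambda:\Lambda\to\bN$. We say that $f$
vanishes on it if $f^{(j)}(\lambda)=0$ for $\lambda\in\Lambda$ and
$0\le j<m_\Lambda(\lambda)$. For $1<p<\infty$ we set
\[
D_p^-(\Lambda,m_\Lambda)=\liminf_{L\to\infty}\ \liminf_{|x|\to\infty}\
\frac1{2L}\sum_{\lambda\in\Lambda\cap[x,\,x+L|x|^{1-p}]}m_\Lambda(\lambda).
\]
For $p=2$ this is the weighted lower Beurling density, at infinity, of the signed
squares $\lambda|\lambda|$. The nodes $\pm r_n$ with multiplicity $k$ have
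$D_2^-=1/\alpha$. Throughout the paper $1/p+1/q=1$.

\begin{tm}\label{th:density}
Let $(\Lambda,m_\Lambda)$ and $(\Gamma,m_\Gamma)$ be sets with multiplicity
whose densities are positive and satisfy
\[
D_p^-(\Lambda,m_\Lambda)^{1/p}\,D_q^-(\Gamma,m_\Gamma)^{1/q}>1 .
\]

(i) If $f\in\cS(\bR)$ vanishes on $(\Lambda,m_\Lambda)$ and $\hat f$ vanishes
on $(\Gamma,m_\Gamma)$, then $f=0$.

(ii) If $f\in\cS(\bR^d)$, and for every unit vector $e$ the functions
$t\mapsto f(te)$ and $t\mapsto\hat f(te)$ vanish on $(\Lambda,m_\Lambda)$ and
$(\Gamma,m_\Gamma)$, respectively, then $f=0$.
\end{tm}

The sets need not be separated, and the multiplicities need not be bounded.
The same proof covers scattered nodes in $\bR^d$. For
$\Lambda\subseteq\bR^d$ let
$\varrho_p(\Lambda)=\limsup_{|x|\to\infty}|x|^{p-1}\operatorname{dist}(x,\Lambda)$.

\begin{tm}\label{th:cover}
Let $\Lambda,\Gamma\subseteq\bR^d$. Assume that $\varrho_p(\Lambda)$ and
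$\varrho_q(\Gamma)$ are finite and
$\varrho_p(\Lambda)^{1/p}\varrho_q(\Gamma)^{1/q}<1/4$. If $f\in\cS(\bR^d)$
vanishes on $\Lambda$ and $\hat f$ vanishes on $\Gamma$, then $f=0$.
\end{tm}

In the literature, uniqueness for irregular nodes has been obtained from bounds
on the individual gaps, beginning with Ramos and Sousa~\cite{RaSo}. The closest
result is due to Kulikov, Nazarov, and Sodin~\cite{KNS}. They prove uniqueness
on the line, together with interpolation formulas, for simple zeros with
$\limsup|\lambda_j|^{p-1}(\lambda_{j+1}-\lambda_j)<1/2$ and the analogous
condition on $\Gamma$. This is the case $d=1$ of Theorem~\ref{th:cover}. Their
non-uniqueness theorem shows that neither the constant $1$ in
Theorem~\ref{th:density} nor, for $d=1$, the constant $1/4$ can be improved.
Adve~\cite{Ad} obtained uniqueness in $\bR^d$ under a covering condition with
a sufficiently small constant. Gap conditions do not take derivatives into
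account, and we are not aware of an earlier result in terms of Beurling
densities.

The passage from gaps to weighted densities was carried out for
shift-invariant spaces by Gr\"ochenig, Romero, and St\"ockler~\cite{GRS}. Their
idea is to replace sampling inequalities by a uniqueness property of weak
limits, and to verify this property by counting zeros of an entire extension,
with multiplicities. We adapt it in three steps.

(i) We take weak limits at infinity, on the scale $|x|^{1-p}$. By the theorem of
Rolle and Jensen's formula, a bandlimited weak limit has bandwidth at least $D_p^-$.

(ii) By compactness this gives a Poincar\'e inequality of high order. It
forces $f$ and $\hat f$ to decay like $e^{-c|x|^p}$ and $e^{-c|\xi|^q}$, so that
both are entire.

(iii) We take weak limits of the entire extensions and bound their bandwidths from
above. This contradicts (i).

The route from moment estimates to a Phragm\'en--Lindel\"of argument follows
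\cite{KNS}, where the starting point is Wirtinger's inequality.

The critical case needs a further argument. We use zeros of high multiplicity to show
that an interpolation formula would be localized, and we contradict this
with an explicit chain of wave packets. Reduction to a fundamental
domain, which we use for a growth estimate, is familiar from \cite{RV,CKMRV}.
Radchenko and Stoller~\cite{RS} used relations between chirp multiplications and
the Fourier transform to construct functions with vanishing samples.

Section~2 introduces the weak limits, and Section~3 relates zeros to decay. The
positive results are proved in Section~4, and Theorem~\ref{th:main}(ii) in
Section~5. Section~6 contains the proofs of three technical lemmas.

\section{Weak limits and sets with multiplicity}
\subsection{Weak limits of ideals}
The smooth functions that vanish on a given set, with or without
multiplicities, form an ideal $\cI$ of $C^\infty(\bR^d)$. We call $G$ a
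\emph{weak limit} of $\cI$ if
\[
g_n(x_n+\cdot/\kappa_n)\longrightarrow G\quad\text{in }C^\infty(\bR^d),
\]
where $g_n\in\cI$, $|x_n|\to\infty$, and $\kappa_n/|x_n|^{p-1}\to1$. The product
of a weak limit with a smooth function is again a weak limit.

Let $\PW_c$ be the space of bounded functions with spectrum in
$\{|\xi|\le c\}$. By the Paley--Wiener--Schwartz theorem, these are the entire
functions with $|G(x+iy)|\le Ce^{2\pi c|y|}$. We define
\[
\sigma_p(\cI)=\inf\{c>0:\ \PW_c\text{ contains a nonzero weak limit of }\cI\},
\]
with $\inf\emptyset=\infty$.

\subsection{Density conditions}
\begin{prop}\label{prop:zeros}
(a) Let $\cI$ consist of the functions that vanish on $(\Lambda,m_\Lambda)$,
either on $\bR$ or along all lines through the origin as in
Theorem~\ref{th:density}(ii). Then $\sigma_p(\cI)\ge D_p^-(\Lambda,m_\Lambda)$.

(b) If $\cI$ consists of the functions that vanish on
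$\Lambda\subseteq\bR^d$, then $\sigma_p(\cI)\ge1/(4\varrho_p(\Lambda))$.
\end{prop}

\begin{proof}
Let $G=\lim G_n\in\PW_c$ be a nonzero weak limit, where
$G_n=g_n(x_n+\cdot/\kappa_n)$.

(a) Assume first that $d=1$. By taking real or imaginary parts, we may assume
that all functions are real-valued. Let $\sigma<D_p^-(\Lambda,m_\Lambda)$. There
is $L$ such that, for every $t$ and all large $n$, the function $G_n$ has at
least $2\sigma L$ zeros in an interval $[t,t+L+o(1)]$, counted with
multiplicities. Near a zero of $G$ of order $j$, the derivative $G_n^{(j)}$ does
not vanish for large $n$, so by Rolle's theorem $G_n$ has at most $j$ zeros
there. Hence $G$ has at least $2\sigma L$ zeros in every interval $[t,t+L]$.

After a translation we may assume that $G$ has no zero in $L\bZ$. The number
of its zeros in the disk of radius $r$ then satisfies
$n(r)\ge4\sigma r-O(1)$, and Jensen's formula gives
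\[
4\sigma R-O(\log R)\le\int_0^R\frac{n(r)}r\,dr
\le cR\int_0^{2\pi}|\sin\theta|\,d\theta+O(1)=4cR+O(1).
\]
Thus $c\ge\sigma$.

In $\bR^d$, choose $y$ with $G(y)\ne0$ and let $e_n$ be the direction of
$x_n+y/\kappa_n$. Along a subsequence $e_n\to e$, and
$G_n(y+te_n)\to G(y+te)$ in $C^\infty(\bR)$. These functions of $t$ are
rescalings of $r\mapsto g_n(re_n)$, so the case $d=1$ applies to
$t\mapsto G(y+te)$.

(b) The function $G$ has a zero in every closed ball of radius
$\varrho=\varrho_p(\Lambda)$. By a theorem of Beurling~\cite{Be}, see
also~\cite{OU}, a function in $\PW_c$ with this property vanishes identically
if $4c\varrho<1$.
\end{proof}

\section{Density of zeros and decay}
In this section $\cI$ is an arbitrary ideal of $C^\infty(\bR^d)$.

\subsection{A Poincar\'e inequality at infinity}
\begin{lemma}\label{lem:local}
Let $0<\sigma<\sigma_p(\cI)$. There is $N_0$ with the following property. If
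$|a|\ge N_0$ and $g\in\cI$ is supported in $\{|x-a|\le|a|/N_0\}$, then
\begin{equation}\label{eq:local}
\norm{|\xi|^N\hat g}_2\ge(\sigma|a|^{p-1})^N\norm g_2
\qquad\text{for all real }N\ge N_0 .
\end{equation}
\end{lemma}

\begin{proof}
Assume that the statement fails for every $N_0=n$, with a point $a_n$ and a
function $g_n$. Put $\kappa_n=|a_n|^{p-1}$, $h_n=g_n(\cdot/\kappa_n)$, and
$P=-\Delta/(4\pi^2)$. By H\"older's inequality, \eqref{eq:local} also fails for
all smaller positive exponents, so that
$\norm{P^jh_n}_2\le\sigma^{2j}\norm{h_n}_2$ for $2j\le n$.

Fix $\sigma<\sigma'<\sigma_p(\cI)$ and let
$Q_n=\sum_{2j\le n}(\sigma')^{-4j}|P^jh_n|^2$. Then
$\int Q_n\le C\int|h_n|^2$. With $w(x)=(1+|x|)^{-d-1}$ and a constant $C'$
independent of $n$, there is therefore a point $y_n$ such that
\[
\int w(x)Q_n(y_n+x)\,dx<C'\int_{|x|\le1}|h_n(y_n+x)|^2dx ,
\]
as one sees by integrating both sides with respect to $y_n$. We normalize the
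last integral to be $1$. By interior elliptic estimates, a subsequence of
$h_n(y_n+\cdot)$ converges in $C^\infty$ to some $G\ne0$ with
\[
\int w\,|P^jG|^2\le C'(\sigma')^{4j},\qquad j\ge0 .
\]
Since $y_n/\kappa_n$ lies within distance $1/\kappa_n$ of the support of $g_n$,
the function $G$ is a weak limit of $\cI$. It grows at most polynomially.

If $\psi\in C_c^\infty$ is supported in $\{|\xi|\ge\sigma''\}$ with
$\sigma''>\sigma'$, then
\[
|\langle\hat G,\psi\rangle|
=|\langle\widehat{P^jG},|\xi|^{-2j}\psi\rangle|
\le C_\psi\,j^{C}(\sigma'/\sigma'')^{2j}\longrightarrow0 .
\]
So $G$ has spectrum in $\{|\xi|\le\sigma'\}$. Multiplying $G$ by a nonzero
Schwartz function with sufficiently small spectrum, we obtain a nonzero weak
limit in $\PW_c$ with $c<\sigma_p(\cI)$. This is a contradiction.
\end{proof}

\subsection{Moments}
To add up the local inequalities we use the following standard cutoff
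functions. Their construction is recalled in Section~6.

\begin{lemma}\label{lem:window}
For $N\ge1$ and $\rho>0$ there is $\eta\in C_c^\infty(\{|x|\le\rho\})$ with
$\norm\eta_2=1$ and $\norm{|\xi|^N\hat\eta}_2\le(CN/\rho)^N$, where $C$
depends only on $d$.
\end{lemma}

\begin{prop}\label{prop:moments}
Let $0<\sigma<\sigma_p(\cI)$. There is $C$ such that, for all
$f\in\cI\cap\cS$ and all real $n\ge C$,
\[
\sigma^{qn}\norm{|x|^{pn}f}_2\le\norm{|\xi|^{qn}\hat f}_2+(Cn)^n\norm f_2 .
\]
\end{prop}

\begin{proof}
Choose $\sigma<\sigma'<\sigma_p(\cI)$, let $N_0$ be associated with $\sigma'$
by Lemma~\ref{lem:local}, and take $K\ge N_0$ with
$\sigma'(1+1/K)^{-p}\ge\sigma$. Let $N=qn\ge N_0$ and $\rho=n^{1/p}\ge1$. The
function $\eta$ of Lemma~\ref{lem:window} satisfies
$\norm{|\xi|^N\hat\eta}_2\le(Cn)^n$.

For $|a|\ge K\rho$ we apply \eqref{eq:local} to $\eta(\cdot-a)f$, on whose
support $|x|\le(1+1/K)|a|$. We square, integrate with respect to $a$, and use
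$(p-1)N=pn$ and Plancherel's theorem. The result is
\[
\frac{(\sigma')^{2N}}{(1+1/K)^{2pn}}\int_{|x|\ge(K+1)\rho}|x|^{2pn}|f|^2dx
\le\iint|\xi+\omega|^{2N}|\hat f(\xi)|^2|\hat\eta(\omega)|^2\,d\xi\,d\omega .
\]
Since $|\xi+\omega|^N\le(1+1/K)^N|\xi|^N+(K+1)^N|\omega|^N$, the square root of
the right-hand side is at most
$(1+1/K)^N\norm{|\xi|^N\hat f}_2+(Cn)^n\norm f_2$. On the remaining ball
$|x|\le(K+1)\rho$ we have $|x|^{pn}\le(Cn)^n$. The claim follows, because
$pn+N=pN$.
\end{proof}

\subsection{The entire extension}
For $f\in\cS$ we define the rates of decay
\begin{equation}\label{eq:rates}
a=\liminf_{|x|\to\infty}\frac{-p\log|f(x)|}{2\pi|x|^p},\qquad
b=\liminf_{|\xi|\to\infty}\frac{-q\log|\hat f(\xi)|}{2\pi|\xi|^q}.
\end{equation}

\begin{prop}\label{prop:type}
If $f\in\cI\cap\cS$ and $0<a,b<\infty$, then
$\sigma_p(\cI)^q\le\dfrac{a}{(p-1)b}$.
\end{prop}

\begin{proof}
By Fourier inversion and Young's inequality, $f$ is entire, bounded on every
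tube $\{|y|\le S\}$, and
\begin{equation}\label{eq:growth}
\log|f(x+iy)|\le\tfrac{2\pi}p\big(b^{1-p}+o(1)\big)|y|^p,\qquad|y|\to\infty,
\end{equation}
uniformly in $x$.

We first select the points at which to take a weak limit. Let
$\Phi(x)=2\pi a|x|^p/p$, and let $y_n$ be a sequence that realizes the first
limit in \eqref{eq:rates}. Put $\ell_n=\nabla\Phi(y_n)$, and let $x_n$ be a
point at which $|f(x)|e^{\ell_n\cdot x}$ attains its maximum on $\bR^d$. Comparing
the values at $x_n$ and $y_n$ gives
\[
\Phi(x_n)-\Phi(y_n)-\ell_n\cdot(x_n-y_n)\le o(|x_n|^p+|y_n|^p).
\]
Since $\Phi$ is strictly convex and homogeneous, $|x_n-y_n|=o(|y_n|)$.
Consequently $|x_n|\to\infty$, $|\ell_n|=O(|x_n|^{p-1})$, and
$\log|f(x_n)|=-(1+o(1))\Phi(x_n)$.

The function $F_n(z)=f(x_n+z)e^{\ell_n\cdot z}/f(x_n)$ satisfies $F_n(0)=1$ and
$|F_n|\le1$ on $\bR^d$. Fix $\lambda>0$, let $S=\lambda|x_n|$, and consider
$\log|F_n(x+\zeta e)|$ in the strip $0\le\im\zeta\le S$, where $x\in\bR^d$ and $e$ is a
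unit vector. This function is subharmonic and bounded above by a linear function. It is at
most $0$ on the lower edge. By \eqref{eq:growth}, on the upper edge it is at
most
\[
E_n+\ell_n\cdot x+(\ell_n\cdot e)\re\zeta,\qquad\text{where }
E_n=\tfrac{2\pi}p\big(b^{1-p}\lambda^p+a+o(1)\big)|x_n|^p .
\]
The product of this bound with $\im\zeta/S$ is harmonic, and by the
Phragm\'en--Lindel\"of principle it is a majorant in the whole strip. Thus
\[
\log|F_n(x+iy)|\le\frac{|y|}{S}\,(E_n+\ell_n\cdot x),\qquad|y|\le S .
\]
It follows that the functions $F_n(\cdot/|x_n|^{p-1})$ are locally bounded on
$\bC^d$. A subsequence converges to a weak limit $G$ of $\cI$ with $G(0)=1$ and
\[
|G(x+iy)|\le e^{2\pi c|y|},\qquad c=\frac{b^{1-p}\lambda^p+a}{p\lambda}.
\]
The choice $\lambda^p=ab^{p-1}/(p-1)$ gives $c^q=a/((p-1)b)$.
\end{proof}

\section{Proof of the uniqueness and interpolation theorems}
\begin{proof}[Proof of Theorems~\ref{th:density} and~\ref{th:cover}]
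In each case $f\in\cI$ and $\hat f\in\cJ$ for two ideals $\cI$ and $\cJ$. By
Proposition~\ref{prop:zeros} there are $0<\sigma_1<\sigma_p(\cI)$ and
$0<\sigma_2<\sigma_q(\cJ)$ with $\sigma_1^q\sigma_2^p>1$. Assume that $f\neq0$,
and write $X_n=\norm{|x|^{pn}f}_2$ and $Y_n=\norm{|\xi|^{qn}\hat f}_2$.
Proposition~\ref{prop:moments}, applied to $f$ and to $\hat f$, gives for large $n$
\[
\sigma_1^{qn}X_n\le Y_n+(Cn)^n,\qquad\sigma_2^{pn}Y_n\le X_n+(Cn)^n .
\]
Hence $X_n+Y_n\le(C'n)^n$. Therefore $e^{c|x|^p}f$ and $e^{c|\xi|^q}\hat f$
belong to $L^2$ for some $c>0$. Since $f$ and $\hat f$ have bounded gradients,
the rates $a$ and $b$ in \eqref{eq:rates} are positive.

If one of them were infinite, Young's inequality would give
\[
\iint|f(x)||\hat f(\xi)|e^{2\pi|x\cdot\xi|}\,dx\,d\xi<\infty,
\]
and by the Beurling--H\"ormander theorem in $\bR^d$~\cite{BDJ} this implies
$f=0$. So both rates are finite. Applying Proposition~\ref{prop:type} to $f$ and
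to $\hat f$, we obtain
\[
\sigma_1^q\sigma_2^p\le\frac a{(p-1)b}\cdot\frac b{(q-1)a}=1,
\]
a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}(i)]
For radial $f\in\cS$ let
\[
|f|_m^2=\sum_{n\ge1}\sum_{j<k}n^{2m}\big(|f^{(j)}(r_n)|^2+|\hat f^{(j)}(r_n)|^2\big).
\]
Let $Ef$ be the radial function obtained by adding the Taylor polynomials of $f$
of degree $k-1$ at the radii $r_n$, $n\ge1$, multiplied by cutoffs with disjoint
supports of width $\asymp n^{-1/2}$ that equal $1$ near $r_n$. For each $N$
there is $m$ with $\norm{Ef}_{(N)}+\norm{E\hat f}_{(N)}\le C|f|_m$.

The functions $f-Ef$ and $\hat f-E\hat f$ vanish to order $k$ on the spheres
$|x|=r_n$. The corresponding ideal satisfies $\sigma_2(\cI)\ge1/\alpha>1$. We
apply Proposition~\ref{prop:moments} with $p=q=2$ and $\sigma>1$ to both
functions and add the two inequalities. For every large $N$ we find
\begin{equation}\label{eq:apriori}
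\norm f_{(N)}\le C_N\big(\norm f_2+|f|_{m(N)}\big).
\end{equation}

We claim that $\norm f_2\le C|f|_m$ for some $C$ and $m$. Otherwise there are radial
$f_m\in\cS$ with $\norm{f_m}_2=1$ and $|f_m|_m\to0$. By \eqref{eq:apriori} this
sequence is bounded in $\cS$. A subsequence converges in $\cS$ to a nonzero
function all of whose samples vanish, which contradicts
Theorem~\ref{th:density}.

Hence, for every $N$, we have $\norm f_{(N)}\le C|f|_m$ with some $m$. The map
from the samples to $f$ is thus bounded from a subspace of a weighted
$\ell^2$-space to $\cH_N$. We extend it to the whole space by orthogonal
projection, let $a_{n,j}$ and $b_{n,j}$, $n\ge1$, be the images of the coordinate
vectors, and put $a_{0,j}=b_{0,j}=0$. The norms of these functions are
$O(n^m)$, and \eqref{eq:formula} follows.
\end{proof}

\section{The critical density}
From now on $d$ is odd, $k=3$, and $r_n=\sqrt{3n}$. We assume that a formula as
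in Theorem~\ref{th:main}(ii) exists and derive a contradiction. On radial
functions we use the involution $Wf=-\hat f$ and the operators
$U_tf=e^{\pi it|x|^2}f$, and we write $f(x)=f_\circ(|x|^2)$.

\subsection{Localization of an interpolation formula}
The bilinear forms $(f,g)\mapsto f^{(j)}(r_n)\langle a_{n,j},g\rangle$ are
pointwise bounded, because the series converge in $\cS'$. By the
Banach--Steinhaus theorem they are equicontinuous. Testing with bump functions at
$r_n$ shows that $|\langle a_{n,j},g\rangle|\le C(1+n)^N\norm g_{(N)}$ for some
$N$. The same holds for $b_{n,j}$.

Let $X\subseteq\cS$ be the annihilator of the range of the finite-rank term. It
has finite codimension. We pair the formula with $g\in X$ and express the radial
derivatives by those of $f_\circ$. This yields functionals
\[
\mu_g(f)=\sum_{n\ge0}\sum_{j=0}^2c_{n,j}(g)\,f_\circ^{(j)}(3n),
\]
which depend linearly on $g$ and, for a fixed $N>d/2$, satisfy
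\begin{gather}
|c_{n,j}(g)|\le C(1+n)^N\norm g_{(N)},\label{eq:coeff}\\
\mu_g(f)=\int gf\qquad\text{for all radial $f\in\cS$ with }Wf=f .\label{eq:repr}
\end{gather}
By Leibniz' rule,
\begin{equation}\label{eq:quad}
t\mapsto\mu_g(U_tf)\ \text{ is a polynomial of degree $\le2$ on each coset of }
\tfrac23\bZ .
\end{equation}

We show that, apart from a small number of linear conditions, $\mu_g$ is
negligible well inside a ball on which $g$ vanishes.

\begin{prop}\label{prop:causal}
For every large $R$ there is a subspace $X_R\subseteq X$ of codimension
$O(\log^4R)$ in $\cS$ with the following property. If $g\in X_R$ vanishes on
$\{|x|<R\}$, then
\[
|c_{n,j}(g)|\le e^{-\log^3R}\norm g_{(N)}\qquad\text{whenever }3n\le R^2/2 .
\]
\end{prop}

The proof relies on a growth estimate, which is proved in Section~6. For
$0<y<1/4$ let
\begin{align*}
\Sigma&=\{\tau\in\bC:|\re\tau|\le1,\ y\le\im\tau\le1/y\},\\
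\Sigma_0&=\{\tau\in\Sigma:4\im\tau\ge1-|\re\tau|\}.
\end{align*}
For a function $F$ on the upper half-plane we write
$F^*(\tau)=(\im\tau)^{d/4}|F(\tau)|$.

\begin{lemma}\label{lem:reduction}
Assume that $F$ is a polynomial of degree $\le2$ on each coset of $\frac23\bZ$,
that $F^*\le\varepsilon$ on $\Sigma_0$, and that
$F^*(\tau)\le F^*(-1/\tau)+\varepsilon$ for $\tau\in\Sigma$ with $|\tau|<1$.
Then $F^*\le\varepsilon e^{C\log^2y}$ on $\Sigma$, with an absolute constant $C$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:causal}]
Let $T=\log^3R$ and $y=T/R^2$, and assume that $\norm g_{(N)}=1$. We apply
$\mu_g$ to the Gaussians $e_\tau(x)=e^{\pi i\tau|x|^2}$ and obtain the analytic
function
\begin{equation}\label{eq:F}
F(\tau)=\mu_g(e_\tau)=\sum_{j=0}^2(\pi i\tau)^j\sum_{n\ge0}c_{n,j}(g)\,e^{3\pi in\tau},
\qquad\im\tau>0 .
\end{equation}
The set $\Sigma_0$ is covered by $O(\log R)$ disks
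$|\tau-\tau_i|\le\frac14\im\tau_i$ with $\tau_i\in\Sigma_0$. By \eqref{eq:coeff},
$|F|\le R^C$ on the disks of twice the radius. Let $X_R$ consist of those
$g\in X$ for which $F$ has a zero of multiplicity at least $10T$ at every
$\tau_i$. These are $O(\log^4R)$ linear conditions. For $g\in X_R$ the Schwarz
lemma gives $|F|\le R^C2^{-10T}$ on $\Sigma_0$, and hence $F^*\le e^{-\pi T}$
there.

Next let $G(\tau)=\int ge_\tau$. Since $g$ vanishes for $|x|<R$, we have
$|G(\tau)|\le Ce^{-\pi R^2\im\tau}$, so that $G^*(\tau)\le Ce^{-\pi T}$ for
$\im\tau\ge y$. We apply \eqref{eq:repr} to
$(I+W)e_\tau=e_\tau-(\tau/i)^{-d/2}e_{-1/\tau}$ and find
\[
F^*(\tau)\le F^*(-1/\tau)+G^*(\tau)+G^*(-1/\tau).
\]
If $|\tau|<1$, then $\im(-1/\tau)\ge\im\tau$. Thus Lemma~\ref{lem:reduction}
applies with $\varepsilon=Ce^{-\pi T}$, and
$|F|\le e^{-\pi T+O(\log^2R)}$ on $[-1,1]+iy$.

The three inner sums in \eqref{eq:F} have period $2/3$. On $[-1,-1/3]+iy$ they
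are recovered from $F(\tau)$, $F(\tau+2/3)$, and $F(\tau+4/3)$ by a Vandermonde
system with bounded inverse. Taking Fourier coefficients, we obtain
\[
|c_{n,j}(g)|\le e^{3\pi ny-\pi T+O(\log^2R)} .
\]
For $3n\le R^2/2$ we have $3\pi ny\le\pi T/2$, and the claim follows.
\end{proof}

\subsection{A recursion for chirps}
In this and the next subsection we regard a radial function $h(\eta)$ as a
function of $s=|\eta|^2$, and we write $[t,h]=U_t\hat h$. Let
$\omega=-e^{\pi id/4}$. For real $t\ne0$, the Fourier transform of $e_t$ is
$|t|^{-d/2}e^{\pi id\operatorname{sgn}(t)/4}e_{-1/t}$. Convolving it with $h$, we
obtain
\begin{equation}\label{eq:W}
W[t,h]=\big[-1/t,\ \omega^{\operatorname{sgn}t}|t|^{d/2}e^{-\pi its}h(t^2s)\big].
\end{equation}
The six numbers $\pm\frac13,\pm1,\pm3$ lie in one coset of $\frac23\bZ$ and are
permuted by $t\mapsto-1/t$. This is the special feature of $k=3$ that we use.
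Put
\[
z(s)=\omega e^{-\pi is},\qquad w(s)=\omega e^{-\pi is/3}.
\]
For three functions $a,b,c$, formula \eqref{eq:W} shows that
\begin{equation}\label{eq:J}
J(a,b,c)=[\tfrac13,a]+[-\tfrac13,b]+[1,c]+[-1,zc]+[-3,\tilde a]+[3,\tilde b]
\end{equation}
is invariant under $W$, where
\[
\tilde a(s)=3^{-d/2}w(s)\,a(s/9),\qquad\tilde b(s)=3^{-d/2}w(s)^{-1}b(s/9).
\]
By \eqref{eq:quad}, $\mu_g$ annihilates a sum $\sum_t[t,h_t]$ over these six
values of $t$ whenever $\sum_tt^jh_t=0$ for $j=0,1,2$. We use this to cancel the
last two terms of $J(a,b,c)$ against the first four terms of $J(a',b',c')$. The
three equations have the solution
\begin{equation}\label{eq:rec}
\begin{gathered}
a'=9\tilde a+15\,\frac{1-z}{1+z}\,(\tilde a+\tilde b),\qquad
b'=9\tilde b-15\,\frac{1-z}{1+z}\,(\tilde a+\tilde b),\\
c'=-\frac{10}{1+z}\,(\tilde a+\tilde b).
\end{gathered}
\end{equation}
Indeed, they are equivalent to
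\begin{gather*}
(1+z)c'+10(\tilde a+\tilde b)=0,\qquad a'+b'=9(\tilde a+\tilde b),\\
a'-b'+3(1-z)c'=9(\tilde a-\tilde b),
\end{gather*}
as one sees by testing with the polynomials $9t^2-1$, $t^2-1$, and $t$.

The denominator $1+z$ vanishes on $d/4+2\bZ$, and this set is mapped into itself
by $s\mapsto9s$. More precisely, the points $s_l=9^ld/4$ satisfy
\begin{equation}\label{eq:resonance}
z(s_l)=-1,\qquad w(s_l)=-e^{-\pi id/2}=\pm i\qquad(l\ge1).
\end{equation}
The second identity is the only place where we use that $d$ is odd.

\subsection{Wave packets}
Fix $L\in\bN$ and a nonzero $\phi\in C_c^\infty(1,2)$. Let $u$ be a large
parameter, and set
\[
\delta=u^{-1/2},\qquad R_l=3^{-l}u\sqrt{s_0},\qquad
u_\nu=u+\nu u^{3/4}\quad(\nu\in\bN,\ \nu\le u^{1/8}).
\]
A \emph{packet of level $l$ and index $\nu$} is a function of the form
\begin{equation}\label{eq:packet}
h(s)=H(\theta,\delta)\,\phi(\theta)\,e^{\pi iu_\nu(s_0+\delta\theta)},
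\qquad s=9^l(s_0+\delta\theta),
\end{equation}
where the amplitude $H$ is a fixed smooth function on $[1,2]\times[0,\delta_0]$.
In the following lemma, which is proved in Section~6, $t,t'$ are fixed. The
implied constants may depend on them and on the levels and amplitudes, but not
on $u$ or on the indices.

\begin{lemma}\label{lem:packets}
Let $h$ and $h'$ be packets, and let $l$ be the level of $h$.

(a) $\norm{[t,h]}_{(m)}=O(u^K)$, where $K$ depends only on $m$ and $d$.

(b) Outside the shell $0.9R_l\le|x|\le1.1R_l$, the function $[t,h]$ and all its
derivatives are $O((u+|x|)^{-m})$ for every $m$.

(c) The $L^2$ inner product of $[t,h]$ and $[t',h']$ is $O(u^{-m})$ for every
$m$, unless $t=t'$ and the two packets have the same level and index.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{th:main}(ii)]
For each $\nu$ let $a_0=a_0^\nu$ be the packet of level $0$ with amplitude $1$,
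and put $b_0=-a_0$ and $c_0=0$. We define $(a_l,b_l,c_l)$ for $1\le l\le L$ by
the recursion \eqref{eq:rec}. In the coordinates \eqref{eq:packet} of level
$l\ge1$ we have
\[
z=-e^{-\pi i9^l\delta\theta},\qquad w=w(s_l)\,e^{-\pi i9^l\delta\theta/3}.
\]
So $\delta/(1+z)$ is smooth for $1\le\theta\le2$ and small $\delta\ge0$, and
equals $1/(\pi i9^l\theta)$ at $\delta=0$. By induction, $\delta^la_l$,
$\delta^lb_l$, and $\delta^lc_l$ are packets of level $l$, while
$\delta^l\tilde a_l$ and $\delta^l\tilde b_l$ are packets of level $l+1$.

Let $A_l(\theta)$ and $B_l(\theta)$ be the amplitudes of $\delta^la_l$ and
$\delta^lb_l$ at $\delta=0$. From \eqref{eq:rec} we obtain inductively
\[
B_l=-A_l,\qquad
A_l=\frac{30\cdot3^{-d/2}}{\pi i\,9^l\theta}\,\big(w(s_l)-w(s_l)^{-1}\big)A_{l-1}.
\]
By \eqref{eq:resonance}, $A_L$ does not vanish on $[1,2]$. Consequently the
$L^2(\bR^d)$-norm of $a_L$ satisfies
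\begin{equation}\label{eq:gain}
\norm{a_L}_2^2\asymp\delta^{1-2L}.
\end{equation}

The function $f_\nu=\sum_{l=0}^LJ(a_l,b_l,c_l)$ is a radial Schwartz function
with $Wf_\nu=f_\nu$. By \eqref{eq:repr} and the choice of the recursion, every
$g\in X$ satisfies
\begin{equation}\label{eq:telescope}
\int gf_\nu=\mu_g\big([\tfrac13,a_0]+[-\tfrac13,b_0]\big)
+\mu_g\big([-3,\tilde a_L]+[3,\tilde b_L]\big).
\end{equation}

We now choose $g$. Let $R=0.8R_L$, and let $\chi$ be a fixed smooth function
that vanishes for $|x|\le0.8$ and equals $1$ for $|x|\ge0.85$. Put
\[
g_\nu=\chi(\cdot/R_L)\,\overline{[\tfrac13,\delta^La_L^\nu]} .
\]
For large $u$ the number of indices $\nu$ exceeds the codimension of $X_R$.
Hence some combination $g=\sum_\nu\gamma_\nu g_\nu$ with $\max_\nu|\gamma_\nu|=1$
belongs to $X_R$. It vanishes for $|x|<R$. We fix $\nu$ with $|\gamma_\nu|=1$ and
estimate the three terms of \eqref{eq:telescope}.

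By Lemma~\ref{lem:packets}(b), the cutoff in the definition of $g$ changes the
left-hand side only by $O(u^{-m})$, for every $m$. By
Lemma~\ref{lem:packets}(c) and \eqref{eq:gain},
\[
\Big|\int gf_\nu\Big|=\delta^L\norm{a_L}_2^2+O(u^{-m})\asymp u^{(L-1)/2}.
\]
By \eqref{eq:coeff} and Lemma~\ref{lem:packets}(a), both $\norm g_{(N)}$ and the
first term on the right-hand side are $O(u^{K_0})$, where $K_0$ depends only on
$N$ and $d$.

The second term involves packets of level $L+1$, multiplied by $\delta^{-L}$.
The nodes with $3n\le R^2/2$ contribute $o(1)$ by Proposition~\ref{prop:causal}.
Since $1.1R_{L+1}<R/\sqrt2$, the other nodes contribute $o(1)$ by
Lemma~\ref{lem:packets}(b) and \eqref{eq:coeff}.

Altogether $u^{(L-1)/2}=O(u^{K_0})$ as $u\to\infty$. This is false for
$L>2K_0+1$.
\end{proof}

\section{Postponed proofs}
\subsection{Proof of Lemma~\ref{lem:window}}
Fix a smooth probability density supported in the unit ball, rescale it to the
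ball of radius $\rho/m$, where $m=\lceil N\rceil+d$, and let $\eta_0$ be the
$m$-th convolution power of the result. Then $\eta_0$ is a probability density
supported in $\{|x|\le\rho\}$, so that $\norm{\eta_0}_2\ge c\rho^{-d/2}$.
Moreover, $|\hat\eta_0(\xi)|\le\min\{1,(S/|\xi|)^m\}$ with $S=Cm/\rho$, and hence
$\norm{|\xi|^N\hat\eta_0}_2\le CS^{N+d/2}$. The function
$\eta=\eta_0/\norm{\eta_0}_2$ has the required properties. \qed

\subsection{Proof of Lemma~\ref{lem:reduction}}
For $v\ge y$ let $\Sigma(v)=\{\tau\in\Sigma:\im\tau\ge v\}$, and let $m(v)$ be
the supremum of $F^*$ on $\Sigma(v)$. Then $m(v)\le\varepsilon$ for $v\ge1/4$.
Let $\kappa=100/81$. It suffices to show that
\begin{equation}\label{eq:step}
m(v)\le Cy^{-3}\big(m(\kappa v)+\varepsilon\big),\qquad y\le v<1/4,
\end{equation}
since the lemma then follows after $O(\log(1/y))$ iterations.

Let $\tau\in\Sigma(v)$ and $\tau'=-1/\tau$. If $|\tau|\le0.9$, then
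$\kappa v\le\im\tau'\le|\tau'|\le1/y$. Three consecutive points of
$\tau'+\frac23\bZ$ lie in $\Sigma(\kappa v)$, and quadratic extrapolation gives
\[
F^*(\tau)\le M:=Cy^{-2}m(\kappa v)+\varepsilon .
\]
The same bound holds on $\Sigma_0$.

Let $\Omega$ be the remaining part of $\Sigma(v)$, where $|\tau|>0.9$ and
$4\im\tau<1-|\re\tau|$. By symmetry it is enough to consider $\tau\in\Omega$ with
$\re\tau>0$. Then $\re\tau>0.86$, $\im\tau<0.035$, and $|\tau|^2<\re\tau$. It
follows that $-10/9<\re\tau'<-1$ and $v\le\im\tau'<1/20$. In the identity
\[
F(\tau')=3F(\tau'+\tfrac23)-3F(\tau'+\tfrac43)+F(\tau'+2),
\]
all three points on the right lie in $\Sigma(v)$. The first two have modulus less
than $0.9$, and the third has positive real part. Therefore
\[
F^*(\tau)\le F^*(2-1/\tau)+7M .
\]
The map $\tau\mapsto2-1/\tau$ decreases $1/(1-\tau)$ by $1$, and
$|1/(1-\tau)|\le1/y$ on $\Sigma$. So the iterates of $\tau$ leave $\Omega$ after
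at most $2/y+1$ steps. This proves \eqref{eq:step}. \qed

\subsection{Proof of Lemma~\ref{lem:packets}}
As a function on $\bR^d$, a packet of level $l$ has the form
$h(\eta)=e^{\pi iv|\eta|^2}A(\eta)$ with $v=9^{-l}u_\nu$. Here $A$ is supported
in the shell $|\eta|=3^l\sqrt{s_0}+O(\delta)$, and
$\partial^\beta A=O(\delta^{-|\beta|})$.

(a) We have $\partial^\beta h=O(u^{|\beta|})$, and the support of $h$ is bounded.
The claim follows because $U_t$ and the Fourier transform are continuous on
$\cS$.

(b) In the integral that defines $\hat h(x)$, the phase
$\pi v|\eta|^2-2\pi x\cdot\eta$ has gradient $2\pi(v\eta-x)$. On the support of
$A$ we have $v|\eta|=(1+o(1))R_l$. Outside the stated shell the gradient is
therefore at least $c(u+|x|)$, and each integration by parts gains a factor
$O(\delta^{-1}/(u+|x|))=O((u+|x|)^{-1/2})$. Derivatives are treated in the same
way.

(c) If $t\ne t'$, the inner product is
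$\int e^{\pi i(t-t')|x|^2}\hat h\,\overline{\hat{h}'}\,dx$. By (b) we may insert a
smooth cutoff to a region where $|x|\asymp u$. All derivatives of $\hat h$ and
$\hat h'$ are bounded uniformly in $u$, since $h$ and $h'$ are bounded and have
bounded supports. Each integration by parts thus gains a factor $O(1/u)$.

If $t=t'$, the inner product equals that of $h$ and $h'$. For different levels the
supports are disjoint. For equal levels and indices $\nu\ne\nu'$, it is the integral of a
smooth compactly supported function of $\theta$, with bounded derivatives, against
$e^{\pi i(u_\nu-u_{\nu'})\delta\theta}$. Since
$|u_\nu-u_{\nu'}|\delta\ge u^{1/4}$, this integral is $O(u^{-m})$ for every
$m$. \qed

\end{document}
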